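\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Ql}{\overline{\bQ}_\ell}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
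\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Uniform potential density for elliptic fibrations over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that rational points are potentially dense on every non-isotrivial elliptic fibration with a section over a projective space, defined over a global function field of characteristic at least five. The degree of the field extension is bounded in terms of the degree of a Weierstrass equation alone. This includes elliptic surfaces of arbitrary geometric genus. The points come from fibers of analytic rank one, which we find by proving a vanishing theorem for the cohomology of spaces of rational functions.
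\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sect:intro}

Rational points on a variety $X$ over a field $K$ are \emph{potentially dense} if $X(L)$ is Zariski dense for some finite extension $L/K$. Campana's conjecture \cite{Cam04} predicts this property over number fields for every elliptic fibration with a section over a rational variety. Bogomolov and Tschinkel \cite{BT00} proved it for elliptic K3 surfaces, and Gong \cite{Gon26} recently treated hyperk\"ahler varieties with Lagrangian fibrations. Lai and Nakahara \cite{LN20} studied the following refinement for elliptic K3 surfaces and algebraic groups.

\begin{defn}[\cite{LN20}]
\emph{Uniform potential density} holds for a collection of varieties $X/K$ if the extensions $L/K$ above can be chosen with degree bounded independently of $X$ and $K$.
\end{defn}

On a K3 surface, one obtains points by applying the group law to a rational or elliptic multisection. There is no such method for elliptic fibrations in general. For instance, a very general complex elliptic surface over $\bP^1$ with a section and with $p_g\geq2$ has no rational multisection besides the zero section \cite{Ulm17}. Our first main theorem establishes the analogue of Campana's prediction over global function fields, in its uniform form, for all non-isotrivial fibrations.

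\begin{thm}
\label{thm:main_density}
Fix an integer $d$. Uniform potential density holds for the collection of varieties
$$
 y^2=x^3+a(t_1,\dots,t_m)\,x+b(t_1,\dots,t_m)
$$
over global function fields of characteristic at least $5$, where $a$ and $b$ are polynomials of degree at most $d$ with $4a^3+27b^2\neq0$ and with non-constant $j$-invariant.
\end{thm}

The theorem applies to elliptic surfaces of Kodaira dimension one and to Calabi--Yau varieties in Weierstrass form of every dimension. By base change, it gives potential density over any geometrically unirational base.

We deduce it from a result over the ground field. Let $K$ be a global function field with constant field $\bF_q$ of characteristic $p\geq5$, and let $E$ be an elliptic curve over $K(t)$. Fix a prime $\ell\ne p$. Let $\cV$ be the middle extension to $\bP^1_K$ of the sheaf formed by the groups $H^1(E_t,\Ql)$, and put
$$
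 T=H^1(\bP^1_{\overline K},\cV)(1).
$$
The Tate conjecture for the associated elliptic surface asserts that the Galois invariants of $T$ are $E(K(t))\otimes\Ql$.

\begin{thm}
\label{thm:main_rankOne}
For every $r$ there is a constant $q_0(r)$ with the following property. Suppose that $q\geq q_0(r)$ and that
\begin{itemize}
\item the points of bad reduction of $E$ on $\bP^1_K$ are separable over $K$ and have total degree at most $r$, and one of them is of multiplicative type;
\item $T^{\Gal(K^s/K)}=0$.
\end{itemize}
Then the set of $t\in\bP^1(K)$ for which $E_t(K)$ has rank exactly one is dense in $\prod_v\bP^1(K_v)$.
\end{thm}

The second hypothesis holds for all but at most $2r$ of the quadratic twists of $E$ by elements of $K^\times$. The first one excludes inseparable families such as that of Conrad, Conrad and Helfgott \cite{CCH05}, whose fibers all have root number $+1$. When the Tate conjecture is known, no twist is needed to obtain density.

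\begin{cor}
\label{cor:main_K3}
Let $X\to\bP^1$ be an elliptic K3 surface or a geometrically rational elliptic surface over $K$ with a section. Suppose that its singular fibers lie over separable points, that one of them is multiplicative, and that $q\geq q_0(24)$. Then $X(K)$ is Zariski dense.
\end{cor}

Over $\bQ$, density on an arbitrary non-isotrivial elliptic surface over $\bP^1$ with a section is known under the parity conjecture together with conjectures on the values of polynomials; see \cite{Hel04,Des19}. Colliot-Th\'el\`ene and Skorobogatov \cite{CTS26} find fibers of rank one in certain pencils whose Jacobians have rational $2$-torsion. Over function fields, Katz's equidistribution theorems \cite{Kat05} describe the $L$-functions of the fibers when the degree of $t$ is fixed and $q\to\infty$. For each $q$, this concerns finitely many fibers. Density requires $q$ to be fixed while the degree of $t$ grows. We prove nothing over number fields, and our method does not cover isotrivial fibrations or fibrations without a section.

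To prove Theorem~\ref{thm:main_rankOne}, we compute the first moment of the central derivatives of the completed $L$-functions of the curves $E_t$, as $t$ runs over functions of large degree $e$ (Theorem~\ref{thm:moment}). The moment is nonzero, so some fiber has analytic rank one. The Gross--Zagier formula, in the form proved by Qiu \cite{Qiu22}, then supplies a point of infinite order. This use of a first moment is classical for quadratic twists \cite{MM91}.

The first few coefficients of the $L$-function can be averaged by a sieve. For the others, we combine a vanishing theorem for cohomology with an exponential bound for Betti numbers. This strategy is taken from work of Ellenberg--Venkatesh--Westerland \cite{EVW16}, Sawin \cite{Saw21}, and Sawin--Shusterman \cite{SS22}; see also \cite{Ma26}. The new ingredient is the vanishing theorem itself (Theorem~\ref{thm:vanishing}). As in the study of hyperplane arrangements \cite{CDO03}, Artin's theorem reduces it to a local statement at the boundary of a compactification. We choose the compactification so that, at the relevant points, the function $t$ degenerates into many independent trinomials. Their monodromy groups have no invariants on positive exterior powers, and the K\"unneth formula gives vanishing in a range linear in $e$.

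\bigskip
\noindent
\textbf{Organization of the paper.}
The parameter spaces and their local systems are introduced in \S\ref{sect:setup}, where we also bound the Betti numbers. The vanishing theorem occupies \S\ref{sect:vanishing}. We compute the first moment and prove Theorem~\ref{thm:main_rankOne} in \S\ref{sect:moment}. The density statements are derived in \S\ref{sect:density}.

\section{Local systems on spaces of rational functions}
\label{sect:setup}

Write $K=\bF_q(C)$ and $k=\overline{\bF}_q$. Until the end of \S\ref{sect:moment}, the curve $E$ satisfies the first hypothesis of Theorem~\ref{thm:main_rankOne}, and $r$ is the exact degree of its bad locus. The letter $Q$ denotes a constant that depends \emph{only on $r$} and may change from line to line. Constants in $O(\cdot)$ and $\ll$ may depend on $K$, $E$ and the model chosen below. The degree $e$ is always large in terms of these data.

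\subsection{Transversal sections}
\label{subsect:sections}

Choose a vector bundle $\cE$ on $C$ with generic fiber $K^2$, and let $\Sigma\to C$ be its bundle of lines. The closure $\cD\subset\Sigma$ of the bad locus is finite and flat of degree $r$ over $C$. It is cut out by a form $\delta$ of degree $r$ on $\cE$ with values in a line bundle $\cM$. Fix a nonzero reduced effective divisor $S$ on $C$ such that, over $C\setminus S$,
\begin{itemize}
\item $\cD$ is \'etale and $E$ extends to an elliptic scheme outside $\cD$;
\item $\cM$ and $\Omega_C$ are trivial.
\end{itemize}
Put $\Sigma^\circ=\Sigma\setminus(\cD\cup\Sigma_S)$. Let $V$ be the lisse sheaf on $\Sigma^\circ$ given by $H^1$ of the elliptic scheme, and let $\cV$ be its direct image on $\Sigma$. Since $p\geq5$, the sheaf $V$ is tame. By Abhyankar's lemma, the restriction of $\cV$ to a curve transversal to the boundary is a middle extension.

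An elliptic curve over a curve over $k$ with a place of multiplicative reduction has geometric monodromy group $\mathrm{SL}_2$ \cite[3.5.5]{Del80}. This applies to the fibers of $\Sigma$ over $C\setminus S$, and tameness then forces $r\geq3$. Let $\mathfrak f\leq2r$ be the degree of the conductor of $V$ on such a fiber.

Let $\cL=\cO_C(\nu S)$, of degree $e=\nu\deg S$. Regard $A=H^0(C,\cE\otimes\cL)$ as an affine space, of dimension $2e+O(1)$, and define
$$
 U=\{x\in A:\ \delta(x)\neq0\text{ and }\dv\delta(x)+S\text{ is reduced}\}.
$$
A section $x\in U$ vanishes nowhere, so it defines a section $t_x$ of $\Sigma$. This section is transversal to the boundary. Hence the groups $H^1(C_k,t_x^*\cV)$ form a lisse sheaf $\cH$ on $U$. It is pure of weight $2$ \cite{Del80}, it is geometrically self-dual, and its rank is $N=\mathfrak fe+O(1)$. For $x\in U(\bF_q)$, the $L$-function of $E_{t_x}/K$ is
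\begin{equation}
\label{eqn:L}
 L_x(u)=\sum_{n=0}^Nc_n(x)u^n,
 \qquad c_n(x)=(-1)^n\tr(\Fr_x\mid\Lambda^n\cH).
\end{equation}
Its central point is $u=1/q$. We work over $k$ from here to the end of \S\ref{sect:vanishing}.

\subsection{Local monodromy}

By a \emph{reflection} we mean a linear involution whose fixed space is a hyperplane.

\begin{lemma}
\label{lemma:reflection}
Let $\Gamma$ be a smooth projective curve over a strictly henselian discrete valuation ring $O\supset k$, and let $\tau\colon\Gamma\to\Sigma$ be a morphism. Suppose that $\tau^*(\cD+\Sigma_S)$ is a relative divisor which is \'etale over $O$ except at one point of the closed fiber. Suppose that it has degree two at this point, which maps to the multiplicative part of $\cD$ over $C\setminus S$. Then an inertia element that exchanges the two nearby points acts on $H^1(\Gamma_{\bar\eta},\tau^*\cV)$ as a reflection.
\end{lemma}

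\begin{proof}
By tameness, the vanishing cycles are supported at the exceptional point. There $\tau^*\cV$ is locally an extension of $j_!\Ql$ by $\Ql$, where $j$ is the inclusion of the complement of the divisor. So the vanishing cycles are concentrated in degree one, and $\Phi^1$ is the sign character of the two points. On the closed fiber $\Gamma_0$ the monodromy is $\mathrm{SL}_2$, so $H^2$ vanishes. The lemma follows from the exact sequence
$$
 0\to H^1(\Gamma_0,\tau^*\cV)\to H^1(\Gamma_{\bar\eta},\tau^*\cV)\to\Phi^1\to0.
$$
\end{proof}

The sheaf $\cH$ may be wildly ramified where many zeros of $\delta(x)$ collide. To control this, we recall a theorem of Vidal \cite{Vid04}; see also \cite[Theorem~1.1]{Guo18}. The fundamental group of a normal connected variety has a \emph{wild part}. This is a set of pro-$p$ elements which is stable under powers and under morphisms of varieties, and which contains the wild inertia groups of all divisorial valuations. For virtual constructible sheaves, write $\cF\sim\cF'$ if they are lisse along some stratification and have equal traces on the wild part of every stratum. Vidal's theorem, applied to reductions modulo $\ell$, says that $\sim$ is preserved by $f^*$ and $Rf_!$. In particular, equivalent sheaves have the same Euler characteristic.

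Let $\cZ\to U$ be the finite \'etale scheme of zeros of $\delta(x)$. Let $\cP$ be the corresponding permutation sheaf, and let $\cP'\subset\cP$ be the summand given by the zeros on the additive part of $\cD$.

\begin{lemma}
\label{lemma:wild}
We have $\cH\sim\cP+\cP'+b\cdot\Ql$ for an integer $b$ independent of $e$. In particular, on a variety dominating $U$, the sheaf $\cH$ is tame along every divisor along which $\cZ$ is tame.
\end{lemma}

\begin{proof}
An elliptic scheme becomes a pullback of the Legendre family after a Galois cover of order prime to $p$, and the Legendre family is tame. Hence $V\sim2\cdot\Ql$. On a component of the smooth part of the boundary, $\cV$ is zero, or a character of order at most two, or $H^1$ of an elliptic scheme. So the pullback of $\cV$ to $U\times C$ is equivalent to $2\cdot\Ql$ minus the constant sheaves on $\cZ$ and on its additive part, minus fixed multiples of the constant sheaves on $U\times\{s\}$ for $s\in S$. Pushing forward to $U$ gives the first assertion. The second follows because wild inertia acts through a finite group.
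\end{proof}

\subsection{Betti numbers}

Write $B(Y,\cF)=\sum_i\dim H^i(Y,\cF)$.

\begin{prop}
\label{prop:betti}
We have $B(U,\Lambda^n\cH)\leq Q^e$ for all $n$.
\end{prop}

\begin{proof}
We use Katz's bound \cite[Theorem~12]{Kat01}: a subscheme of $\A^\alpha$ cut out by $\beta$ equations of degree at most $d$ has total compactly supported Betti number at most $3(d+2)^{\alpha+\beta}$. All the varieties below are smooth, so duality gives the same bound without supports.

Trivialize $\cM$ outside $S$. For $x\in U$, the function $\delta(x)$ has a fixed polar divisor $D_\infty$, supported on $S$ and of degree $re+O(1)$. Let $\partial$ be a vector field without zeros or poles outside $S$. It maps $\cO(D_\infty)$ to $\cO(D_\infty+D')$ for an effective divisor $D'$ supported on $S$ and independent of $e$. Let $\widetilde U$ parametrize a section $x\in A$, inverses of the leading coefficients of $\delta(x)$ at $S$, and a solution of
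$$
 f_1\delta(x)+f_2\,\partial\delta(x)=1,
 \qquad f_1\in H^0(2D_\infty+D'),\quad f_2\in H^0(2D_\infty).
$$
This is an affine variety, and it is an affine bundle over $U$ because $H^1(D_\infty)=0$.

Let $Y$ be a general affine linear section of $\widetilde U$ of any dimension. Let $\mathbb T\to Y$ be the Weil restriction of $\G_m$ along $\cZ$. The solutions of
$$
 f_3f_4=1+\delta(x)f_5,
 \qquad f_3,f_4\in H^0(2D_\infty),\quad f_5\in H^0(3D_\infty)
$$
form an affine bundle over $\mathbb T$. Thus an affine bundle over $\mathbb T\times_Y\mathbb T$ is defined by at most $Qe$ equations of degree at most $r+1$ in at most $Qe$ variables. Its total Betti number is at most $Q^e$. The $a$-th direct image of $\Ql$ from $\mathbb T\times_Y\mathbb T$ to $Y$ is $\Lambda^a(\cP\oplus\cP)$. Squaring acts on it by $2^a$, so the Leray spectral sequence degenerates. Taking summands, we get
$$
 \sum_aB(Y,\Lambda^a(\cP\oplus\cP'))\leq Q^e.
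$$

Wild parts are stable under powers, so Lemma~\ref{lemma:wild} gives $\Lambda^n\cH\sim\sum_a\binom b{n-a}\Lambda^a(\cP\oplus\cP')$. Hence $|\chi(Y,\Lambda^n\cH)|\leq Q^e$. For a general hyperplane section $Y'\subset Y$, Artin vanishing and the weak Lefschetz theorem \cite[Corollary~3.4.1]{Kat93} give
$$
 B(Y,\Lambda^n\cH)\leq|\chi(Y,\Lambda^n\cH)|+2B(Y',\Lambda^n\cH).
$$
Since $\dim\widetilde U\leq Qe$, induction on $\dim Y$ finishes the proof.
\end{proof}

\section{Vanishing of cohomology}
\label{sect:vanishing}

Fix an integer $\mu$ with $160r\leq\mu\leq160r+2$ and $p\nmid\mu(\mu-1)$. In this section we prove the following.

\begin{thm}
\label{thm:vanishing}
If $n\geq e/16$ and $i\leq e/(4r\mu^2)$, then $H^i(U,\Lambda^n\cH)=0$.
\end{thm}

\subsection{A family of trinomials}
\label{subsect:trinomials}

Let $s\in(C\setminus S)(k)$. Let $w_1,\dots,w_r$ be the points of $\cD$ on $\Sigma_s$, with $w_1$ multiplicative. Fix a nonzero vector $\bb\in\cE_s$ whose direction is not among the $w_i$. Consider nonzero vectors $\ba,\bg\in\cE_s$ such that the $r+3$ directions $[\ba],[\bb],[\bg],w_i$ are distinct. For $\lambda\neq0$, put
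$$
 \varphi_{\lambda,\sigma}(z)=[\ba+\sigma z\bb+\lambda z^\mu\bg]\in\Sigma_s.
$$
Write $l_{\mathbf v}(w)=\det(w,\mathbf v)$, and let $\psi=l_\bb^\mu/(l_\ba^{\mu-1}l_\bg)$, a separable rational function on $\Sigma_s$.

The trinomial $\det(w_i,\ba+\sigma z\bb+\lambda z^\mu\bg)$ has a multiple root exactly when
$$
 \lambda=\kappa_i\sigma^\mu,
 \qquad \kappa_i=(-1)^\mu(\mu-1)^{\mu-1}\mu^{-\mu}\psi(w_i).
$$
In that case it has one double root, and the monodromy around this curve exchanges the two nearby roots. The vector $\ba+\sigma z\bb+\lambda z^\mu\bg$ has a zero exactly when $\lambda=\kappa_0\sigma^\mu$, for a further nonzero constant $\kappa_0$.

\begin{defn}
The pair $(\ba,\bg)$ is \emph{good} if the above directions are distinct, $\kappa_0,\dots,\kappa_r$ are distinct, and $\psi$ is unramified at $w_1$.
\end{defn}

Good pairs form an open set which is stable under scaling $\ba$ and $\bg$. To see that it is nonempty, take a coordinate with $l_\bb=1$, $l_\ba=w-\alpha$, $l_\bg=w-\gamma$. Then $\kappa_0=-(\alpha-\gamma)^{-\mu}$. As functions of $\gamma$, the constants $\kappa_0,\kappa_1,\dots,\kappa_r$ have their poles at the distinct points $\alpha,w_1,\dots,w_r$. The only critical point of $\psi$ outside its zeros and poles is $((\mu-1)\gamma+\alpha)/\mu$, which moves with $\gamma$.

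For a good pair, put
$$
 W=\{\theta\in\A^1:\ \kappa_i\theta^\mu\neq1\text{ for }0\leq i\leq r\}.
$$
Call an element of $\pi_1(W)$ \emph{reflecting} if it lies in an inertia group at a point with $\kappa_1\theta^\mu=1$ and acts nontrivially on the square root of a uniformizer there.

\begin{lemma}
\label{lemma:trinomial}
The lisse sheaf $\theta\mapsto H^1(\bP^1,\varphi_{1,\theta}^*\cV)$ on $W$ has a semisimple direct summand $\cB$ such that
\begin{enumerate}
\item $\mathfrak f\mu-2r-6\leq\rk\cB\leq2r\mu$;
\item reflecting elements act on $\cB$ as reflections;
\item for $a\geq1$, no nonzero vector of $\Lambda^a\cB$ is fixed by all reflecting elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta\subset\A^2$ be the complement of the curves $\lambda=0$ and $\lambda=\kappa_i\sigma^\mu$. The groups $H^1(\bP^1,\varphi_{\lambda,\sigma}^*\cV)$ form a lisse sheaf of rank $\mathfrak f\mu-4$ on $\Theta$. It is semisimple by purity. We identify it with a Radon transform. The finite map
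$$
 \G_m\times(\Sigma_s\setminus\{[\ba],[\bb],[\bg]\})\longrightarrow\G_m^2,
 \qquad(z,w)\mapsto(\xi_1,\xi_2)=(z^\mu l_\bg/l_\ba,\ zl_\bb/l_\ba)
$$
pulls the line $1+\lambda\xi_1+\sigma\xi_2=0$ back to the graph of $\varphi_{\lambda,\sigma}$. The direct image of $\cV$ under this map is the pullback of $\psi_*\cV$ by the function $\xi_2^\mu/\xi_1$, which has connected fibers.

We claim that $\psi_*\cV$ is generically irreducible. It is generically semisimple, so by Mackey's criterion it suffices to show that the two pullbacks of $V$ to a non-diagonal component of $\{\psi(w)=\psi(w')\}$ are not isomorphic; both are irreducible. Such a component contains a point $(w_1,w')$. We have $w'\neq w_1$ because $\psi$ is unramified at $w_1$. Then $w'\notin\cD$ because the $\kappa_i$ are distinct. At this point the first pullback has infinite local monodromy and the second is unramified. This proves the claim.

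So the intermediate extension of the direct image is a simple perverse sheaf $\cF$ on $\bP^2$, and our sheaf agrees generically with its Radon transform. The Radon transform is an equivalence on perverse sheaves modulo constant ones (\cite{Bry86}, \cite[Chapter~IV]{KW01}). Our sheaf is therefore the sum of a constant sheaf and at most one non-constant irreducible sheaf $\cB_0$. By the decomposition theorem, the constant part contributes to $H^{-2}$ of the Radon transform. This group is $H^{-1}(\bP^2,\cF)$, and it injects into
$$
 H^{-1}(\G_m^2,\cF)=H^1(\Sigma_s\setminus\{[\ba],[\bb],[\bg]\},\cV),
$$
which has dimension at most $2r+2$. Hence $\rk\cB_0$ satisfies the bounds in~(1).

The map $\G_m\times W\to\Theta$, $(\rho,\theta)\mapsto(\rho^\mu,\rho\theta)$, is a Galois \'etale cover, unramified along the curve $\lambda=\kappa_1\sigma^\mu$. Rescaling $z$ shows that the pullback of $\cB_0$ comes from a sheaf $\cB$ on $W$. Lemma~\ref{lemma:reflection} gives~(2).

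Write each of these reflections as $v\mapsto v-\phi(v)\epsilon$, with $\phi(\epsilon)=2$. They are permuted by conjugation by $\pi_1(\Theta)$. As $\cB_0$ is irreducible, the forms $\phi$ span its dual. If $\omega\in\Lambda^a\cB$ is fixed by a reflection, then $\epsilon\wedge\iota_\phi\omega=0$. Contracting with $\phi$ gives $\iota_\phi\omega=0$. This proves~(3).
\end{proof}

\subsection{A compactification}

Put $m=\lfloor e/(\mu+2)\rfloor$ and choose distinct points $s_1,\dots,s_m\in(C\setminus S)(k)$. The line bundle $\cL'=\cL(-\mu\sum s_j)$ has degree $e'$ with $2m\leq e'\leq2m+\mu+1$. Put $A'=H^0(\cE\otimes\cL')$, and choose a complement $G_j$ to $A'$ in $H^0(\cE\otimes\cL'(\mu s_j))$. Then $A=A'\oplus\bigoplus G_j$. Fix $b_j\in G_j$ having a simple pole at $s_j$ whose leading coefficient $\bb_j$ does not point to $\cD$.

Let $\widehat P$ be the affine space with coordinates $x'\in A'$, $g_j\in G_j$, and $\lambda_j,\sigma_j\in k$. Map it to $A$ by
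\begin{equation}
\label{eqn:param}
 x=x'+\sum_{j=1}^m(\lambda_jg_j+\sigma_jb_j).
\end{equation}
Give $\lambda_j$ and $g_j$ weight one, and give $x'$ and $\sigma_j$ weight two. Let $P$ be the resulting weighted projective space, and let $\jmath\colon U_P\to P$ be the inclusion of the locus where $x\in U$. On this locus every $\lambda_j$ is nonzero. Normalizing $\lambda_1=1$ identifies $U_P$ with $U\times\G_m^{m-1}\times\A^m$. Hence
\begin{equation}
\label{eqn:inject}
 H^i(U,\Lambda^n\cH)\hookrightarrow H^i(P,R\jmath_*\Lambda^n\cH).
\end{equation}

Let $P^0\subset P$ be the locus where all $\lambda_j$ and $\sigma_j$ vanish. At a point of $P^0$, call the index $j$ \emph{good} if $x'(s_j)$ and the coefficient of the pole of order $\mu$ of $g_j$ form a good pair with respect to $\bb_j$.

\begin{defn}
A point of $P^0$ is \emph{admissible} if
\begin{itemize}
\item at most $m/(2r\mu)$ indices fail to be good, and
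\item $\delta(x')\neq0$, and the part of its divisor supported at $S$, at the $s_j$, or at multiple zeros has degree at most $m$.
\end{itemize}
Here $x'$ is regarded as a section of $\cE\otimes\cL'$.
\end{defn}

\begin{lemma}
\label{lemma:admissible}
The inadmissible points have codimension at least $m/(2r\mu)$ in $P^0$.
\end{lemma}

\begin{proof}
Since $e'\geq2m$, the space $A'$ surjects onto the sections of $\cE\otimes\cL'$ over any effective divisor of degree at most $m+1$. So the pairs at the points $s_j$ are independent, which handles the first condition.

If the second fails, then $\delta(x')$ vanishes on a divisor of degree $m$ or $m+1$ whose points outside $S\cup\{s_j\}$ have multiplicity at least two. Vanishing to order $a$ at a given point imposes at least $a/r$ conditions. Indeed, in a suitable local basis, $\delta$ is a unit times a monic polynomial of degree $r$ in the first coordinate. Given the second coordinate, the first is determined to order $\lceil a/r\rceil$ up to finitely many choices. Outside $S$, vanishing to order two imposes two conditions, because $\cD$ is \'etale there. A moving point of multiplicity $a\geq2$ therefore imposes at least $\max(2,a/r)-1\geq a/(2r)$ conditions. In total we get codimension at least $m/(2r)$.
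\end{proof}

\subsection{Local vanishing}

\begin{prop}
\label{prop:local}
If $n\geq10rm$, the stalk of $R\jmath_*\Lambda^n\cH$ at an admissible point has no cohomology in degrees less than $m/(2\mu)$.
\end{prop}

We divide the proof into three steps. Some $g_j$ is nonzero at an admissible point, so $\widehat P\setminus\{0\}\to P$ is a $\G_m$-torsor near it. We may thus work on an \'etale neighborhood of a lift $o\in\widehat P$. Let $J$ be the set of good indices.

\subsubsection{Equations for the boundary}

At $o$, the divisor of $\delta(x)$ is $\dv\delta(x')+r\mu\sum s_j$. It has three disjoint parts:
\begin{itemize}
\item the part $D_0$ supported at $S$, at the $s_j$ with $j\notin J$, or at multiple zeros of $\delta(x')$, which has degree at most $3m/2$;
\item the points $s_j$ with $j\in J$, each of multiplicity $r\mu$;
\item simple zeros outside $S$, which remain so near $o$.
\end{itemize}

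We first separate $D_0$ from the variables $(\lambda_j,\sigma_j)_{j\in J}$. Consider the scheme of pairs consisting of a point of $\widehat P$ and an effective divisor $D\leq\dv\delta(x)$ of degree $\deg D_0$. Addition of divisors is \'etale at disjoint divisors, so this scheme is \'etale over $\widehat P$ at $(o,D_0)$. For $D$ near $D_0$, choose a linear splitting $\varsigma_D$ of the surjection $A'\to H^0(D,\cE\otimes\cL')$, depending algebraically on $D$. Replace the coordinate $x'$ by
$$
 x''=x'+\varsigma_D\Big(\sum_{j\in J}(\lambda_jg_j+\sigma_jb_j)\big|_D\Big).
$$
On $D$ we have $x=x''+\sum_{j\notin J}(\lambda_jg_j+\sigma_jb_j)$. So the condition $D\leq\dv\delta(x)$ no longer involves $(\lambda_j,\sigma_j)_{j\in J}$. This gives an \'etale local decomposition
\begin{equation}
\label{eqn:product}
 \widehat P\simeq\cJ\times\prod_{j\in J}\A^2_{\lambda_j,\sigma_j}
\end{equation}
in which $D$ depends only on the first factor. Let $\cJ^\circ\subset\cJ$ be the open set where $D+S$ is reduced.

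Now let $j\in J$ and let $y$ be a local parameter at $s_j$. Omitting the index $j$, we can write $x$ in a local trivialization of $\cL$ as
$$
 y^\mu\ba(y)+\sigma y^{\mu-1}\bb(y)+\lambda\bg(y),
$$
where the three vectors specialize at $o$ and $y=0$ to $\bb_j$ and the good pair. The zeros of $\delta(x)$ on the $i$-th branch of $\cD$ are the zeros of a function
$$
 F_i=\alpha y^\mu+\sigma\beta y^{\mu-1}+\lambda
$$
with $\alpha$ and $\beta$ units. We have
$$
 \partial F_i/\partial y=y^{\mu-2}\big(y(\mu\alpha+y\alpha')+\sigma((\mu-1)\beta+y\beta')\big).
$$
For $\lambda\neq0$, a multiple zero must be the simple zero of the second factor, which has the form $y=\sigma\cdot(\text{unit})$. Substituting in $F_i$, we find that a multiple zero occurs exactly when $\lambda=\widetilde\kappa_i\sigma^\mu$, where $\widetilde\kappa_i$ is a unit with value $\kappa_i$ at $o$. This zero is double. Since $\partial F_i/\partial\lambda$ is a unit, the monodromy around this divisor exchanges the two nearby zeros.

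Two branches have a common zero only where $x$ vanishes. Taking determinants of $x$ with $\bg(y)$ and with $\bb(y)$ shows in the same way that, for $\lambda\ne0$, this happens exactly when $\lambda=\widetilde\kappa_0\sigma^\mu$, with $\widetilde\kappa_0(o)=\kappa_0$. Thus, near $o$, the condition $x\in U$ says that the first coordinate in \eqref{eqn:product} lies in $\cJ^\circ$ and that
\begin{equation}
\label{eqn:boundary}
 \lambda_j\prod_{i=0}^r(\lambda_j-\widetilde\kappa_{ij}\sigma_j^\mu)\neq0
 \qquad\text{for all }j\in J.
\end{equation}

\subsubsection{Reduction to a product of curves}

By \cite{dJ96}, there is an alteration $\cJ'\to\cJ$ with $\cJ'$ smooth such that $D$ becomes a sum of sections and the preimage of $\cJ\setminus\cJ^\circ$ is a strict normal crossings divisor. In each factor $\A^2$, substitute $\lambda_j=\rho_j^\mu$ and blow up $\rho_j=\sigma_j=0$. This gives an alteration $Y$ of our neighborhood, with $Y$ smooth. Let $\jmath'\colon U_Y\to Y$ be the inclusion of the preimage of $U$.

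The fiber of $Y$ over $o$ is a product of a fiber of $\cJ'\to\cJ$ with $(\bP^1)^J$. We use the coordinates $\theta_j=\sigma_j/\rho_j$ on the latter. Near this fiber, $Y\setminus U_Y$ consists of
\begin{enumerate}
\item[(a)] the boundary of $\cJ'$ and the exceptional divisors, and
\item[(b)] the strict transforms of $\rho_j=0$ and the divisors $\widetilde\kappa_{ij}\theta_j^\mu=1$.
\end{enumerate}
These cross normally. Indeed, the values $\kappa_{ij}$ are distinct for fixed $j$, and the units $\widetilde\kappa_{ij}$ are constant on the fiber.

The cover $\cZ$ is tame along all these divisors. The points of $D$ are rational over $\cJ'$. The zeros near $s_j$ are unramified along the boundary of $\cJ'$ and along divisors belonging to other indices. They are unramified along the $j$-th exceptional divisor, as one sees by dividing $y$ by $\rho_j$. Along the divisors (b), their ramification indices divide $\mu-1$ or $2$. By Lemma~\ref{lemma:wild}, the sheaf $\cH$ is tame along $Y\setminus U_Y$.

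A lisse sheaf on a smooth variety is a direct summand of the derived direct image of its pullback to a smooth alteration. By proper base change and the Leray spectral sequence for the projection to $\cJ'$, it is enough to prove the required vanishing for
$$
 R\Gamma\big(Z,(R\jmath'_*\Lambda^n\cH)|_Z\big),
 \qquad Z=\{\text{point}\}\times(\bP^1)^J.
$$

The divisors (a) that meet $Z$ contain it. The divisors (b) are transversal to $Z$, and their complement in $Z$ is $Z^\circ=\prod_{j\in J}W_j$, with $W_j$ as in \S\ref{subsect:trinomials}. Choose equations $f_1,\dots,f_a$ near $Z^\circ$ for the divisors (a), taking $\rho_j$ for the $j$-th exceptional divisor. Abhyankar's lemma gives the following standard description. After adjoining the roots of the $f_i$ of order prime to $p$, a tame lisse sheaf $\cF$ on $U_Y$ extends across $Z^\circ$. Its restriction $\Psi\cF$ is a tame lisse sheaf on $Z^\circ$ with an action of the tame inertia group $I$ of the $f_i$. The functor $\Psi$ is exact and commutes with tensor operations. The local monodromy of $\Psi\cF$ at $\kappa_{ij}\theta_j^\mu=1$ is that of $\cF$ along the corresponding divisor. Finally,
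$$
 R\Gamma(Z,(R\jmath'_*\cF)|_Z)=R\Gamma(Z^\circ,(R\jmath'_*\cF)|_{Z^\circ}),
 \qquad (R^b\jmath'_*\cF)|_{Z^\circ}=H^b(I,\Psi\cF).
$$
The last sheaf is a subquotient of a sum of copies of $\Psi\cF$. So it suffices to prove that
\begin{equation}
\label{eqn:goal}
 H^i(Z^\circ,\mathcal G)=0\quad\text{for }i<m/(2\mu)
\end{equation}
for every irreducible constituent $\mathcal G$ of $\Lambda^n\Psi\cH$.

\subsubsection{The K\"unneth formula}

Let $\cB_j$ be the sheaf on $W_j$ given by Lemma~\ref{lemma:trinomial}, and also its pullback to $Z^\circ$.

\begin{lemma}
\label{lemma:decomposition}
The semisimplification of $\Psi\cH$ is $\cR\oplus\bigoplus_{j\in J}\cB_j$, where $\rk\cR\leq9rm$ and the reflecting elements of every factor $W_j$ act trivially on $\cR$.
\end{lemma}

\begin{proof}
Let $O=k(Z)[[\tau]]$. Since $Y$ is smooth, there is a map $\Spec O\to Y$ extending the generic point of $Z$ and sending every $f_i$ to $\tau$. We can compute the generic fiber of $\Psi\cH$ along this map.

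Blow up $C_O$ at the point $s_j$ of its closed fiber. On the exceptional curve, with coordinate $z=\tau/y$, the section $t_x$ restricts to $\varphi_{1,\theta_j}$. Remove the strict transform of the closed fiber, and then the preimage of $\cD\cup\Sigma_S$. We obtain a smooth curve $\Gamma$ over $O$ on which $V$ is lisse. Nearby cycles give Galois equivariant maps
$$
 H^1_c(\Gamma_{\bar 0},V)\to H^1_c(\Gamma_{\bar\eta},V)\to H^1(\Gamma_{\bar\eta},V)\to H^1(\Gamma_{\bar0},V)
$$
whose composite forgets supports. The image of the middle map is the fiber of $\cH$, and the image of the composite is $H^1(\bP^1,\varphi_{1,\theta_j}^*\cV)$. Hence $\cB_j$ is a subquotient of $\Psi\cH$.

By Lemma~\ref{lemma:trinomial}(3), no $\cB_j$ has a trivial constituent. So the $\cB_j$ have no constituents in common, and we obtain the decomposition. A reflecting element of $W_j$ acts as a reflection on $\Psi\cH$ by Lemma~\ref{lemma:reflection}. It also acts as a reflection on $\cB_j$, so it acts trivially on $\cR$. Since $N=\mathfrak f(e'+\mu m)+O(1)$, we have
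$$
 \rk\cR\leq\mathfrak fe'+\mathfrak f\mu(m-|J|)+(2r+6)m+O(1)\leq(6r+7)m+O(1).
$$
This is at most $9rm$ because $r\geq3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
The tame fundamental group of $Z^\circ$ is the product of those of the $W_j$ \cite[\S5]{Org03}. So its irreducible representations are external tensor products. By Lemma~\ref{lemma:decomposition}, every constituent $\mathcal G$ of $\Lambda^n\Psi\cH$ is a direct summand of a sheaf
$$
 \mathop{\boxtimes}_{j\in J}\big(\Lambda^{n_j}\cB_j\otimes\cR_j\big),
 \qquad\sum n_j\geq n-9rm\geq rm,
$$
where $\boxtimes\cR_j$ is a constituent of an exterior power of $\cR$. Reflecting elements act trivially on $\cR_j$. Lemma~\ref{lemma:trinomial}(3) therefore gives $H^0(W_j,\Lambda^{n_j}\cB_j\otimes\cR_j)=0$ whenever $n_j>0$. Since $n_j\leq2r\mu$, there are at least $m/(2\mu)$ such indices. The K\"unneth formula proves \eqref{eqn:goal}.
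\end{proof}

\subsection{Proof of the vanishing theorem}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Put $h=\lfloor m/(2r\mu)\rfloor-1$, so that $h\geq e/(4r\mu^2)$ for large $e$. Cut $P$ by the $2m$ ample divisors $\lambda_j=0$ and $\sigma_j=0$, and then by general very ample divisors, until a subvariety $P'\subset P^0$ of dimension $h$ remains. By Lemma~\ref{lemma:admissible}, all its points are admissible.

Let $\cF\in{}^pD^{\geq a}$ be a complex on a projective variety. By Artin's theorem \cite[\S4.1]{BBD82}, restriction to an ample divisor is injective on $H^i$ for $i<a$, and the restricted complex lies in ${}^pD^{\geq a-1}$. Apply this repeatedly to $\cF=R\jmath_*\Lambda^n\cH$, which lies in ${}^pD^{\geq\dim P}$. We get injections
$$
 H^i(P,\cF)\hookrightarrow H^i(P',\cF)\qquad\text{for }i\leq h.
$$
Our choice of $\mu$ gives $10rm\leq e/16\leq n$. So the groups on the right vanish by Proposition~\ref{prop:local}, and \eqref{eqn:inject} finishes the proof.
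\end{proof}

\section{The first moment}
\label{sect:moment}

We return to the field $\bF_q$ and assume that $q>r$. For a closed point $\pi\in C$, write $|\pi|=q^{\deg\pi}$. Call $\pi$ \emph{bad} for a section $x$ if $\pi\in S$ and $\delta(x)$ vanishes at $\pi$, or if $\pi\notin S$ and $\delta(x)$ vanishes at $\pi$ to order at least two. Thus $U(\bF_q)$ consists of the sections with no bad point. Put
$$
 L_{x,\pi}(u)=\det(1-u^{\deg\pi}\Fr_\pi\mid\cV_{[x(\pi)]})^{-1},
$$
except that we put $L_{x,\pi}=1$ if $x(\pi)=0$ or if $\pi\in S$ is bad. The product of these factors extends the definition \eqref{eqn:L} of $c_n(x)$ to all $x\in A(\bF_q)$. Expanding it writes $c_n(x)=\sum_Fc_F(x)$ as a sum over effective divisors of degree $n$, where $c_F(x)$ depends only on $x|_F$. The Hasse bound gives
\begin{equation}
\label{eqn:trivial}
 \sum_{\deg F=n}\max_x|c_F(x)|\ll q^{2n}.
\end{equation}

\subsection{The Euler product}

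Let $M_\pi(u)$ be the average, over $x$ modulo $\pi^2$, of the function that equals $L_{x,\pi}(u)$ if $\pi$ is not bad and $0$ otherwise. It is independent of $e$. Put
$$
 M(u)=\prod_\pi M_\pi(u)=\sum_nm_nu^n.
$$
The role of $T$ in the next lemma is familiar from Rosen and Silverman's work on Nagao's conjecture \cite{RS98}.

\begin{lemma}
\label{lemma:euler}
The function $M$ is holomorphic for $|u|<q^{-7/8}$. If $T^{\Gal(K^s/K)}=0$, then $M(1/q)\neq0$.
\end{lemma}

\begin{proof}
By tameness, $T$ extends to a lisse sheaf on $C\setminus S$, pure of weight $0$, with fibers $H^1(\Sigma_{\bar\pi},\cV)(1)$. A point $\pi\notin S$ is bad with probability at most $(r+1)|\pi|^{-2}$. Apply the trace formula on $\Sigma_\pi$ to $\cV$ and to $\Sym^2V$, neither of which has geometric invariants. For the higher terms use the Hasse bound. With $v=u^{\deg\pi}$ and $|u|\leq q^{-7/8}$, we obtain
\begin{align*}
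 M_\pi(u)&=1-\tr(\Fr_\pi\mid T)\,v
 +O\big(|\pi|^{-2}+|\pi|^{-1}|v|+|\pi|^{1/2}|v|^2+|\pi|^{3/2}|v|^3\big)\\
 &=\det(1-v\Fr_\pi\mid T)\,\big(1+O(|\pi|^{-9/8})\big).
\end{align*}
Hence $M$ is the product of an absolutely convergent Euler product with
$$
 \frac{\det(1-u\Fr\mid H^2_c((C\setminus S)_k,T))}{\det(1-u\Fr\mid H^1_c((C\setminus S)_k,T))}.
$$
The denominator has no zeros with $|u|<q^{-1/2}$ \cite{Del80}. As $T$ is geometrically semisimple, the numerator vanishes at $1/q$ only if $T$ has nonzero Galois invariants.

Finally, every $M_\pi(1/q)$ is positive. Indeed, the local factors of an elliptic curve are positive at the central point, and $\pi$ is not always bad because $q>r$. So the convergent product is nonzero at $1/q$.
\end{proof}

\subsection{Averages of the coefficients}

Write $|A|=\#A(\bF_q)$.

\begin{lemma}
\label{lemma:small}
For $n\leq e/16$, we have
$$
 \frac1{|A|}\sum_{x\in U(\bF_q)}c_n(x)=m_n+O(Q^eq^{n-e/16}).
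$$
\end{lemma}

\begin{proof}
We first count sections with many bad points. Put $a=\lfloor e/8\rfloor$. Consider the tuples $(x,y_1,\dots,y_a)$ such that $\delta(x)\neq0$ and the $y_i$ are distinct multiple zeros of $\delta(x)$ outside $S$. The space $A$ surjects onto the first-order jets at $a$ points. At each point the condition defines a union of $r+1$ linear subspaces of codimension two. So the tuples form a variety of pure dimension $\dim A-a$, which is quasi-finite over $A$. The closure of its image is a cone $A_1$ of pure codimension $a$.

Intersect $A_1$ with a general $\bP^a\subset\bP(A)$. Each intersection point gives at least $a!$ isolated solutions in $\bP^a\times C^a$ of the equations $\delta(x)(y_i)=\partial\delta(x)(y_i)=0$. These are sections of globally generated line bundles, of degree $r$ in $x$ and of degree $re+O(1)$ in $y_i$. B\'ezout's inequality gives
$$
 \deg A_1\leq\frac{(2r(re+O(1)))^a}{a!}\leq Q^e,
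 \qquad\text{so}\qquad\#A_1(\bF_q)\leq Q^eq^{-a}|A|.
$$

Now replace the indicator function of $U$ by $\sum_G(-1)^{\#G}$, where $G$ runs over the sets of bad points of total degree at most $e/4$. This changes nothing unless $x\in A_1$ or $\delta(x)=0$. If $\delta(x)\neq0$, the sum has at most $2^{re+O(1)}$ terms. There are $O(q^e)$ sections with $\delta(x)=0$, and for these it has $O(q^{e/4})$ terms. By \eqref{eqn:trivial}, the resulting error is within the stated bound.

For each $F$ of degree $n$ and each such $G$, the divisor $F+2G$ has degree at most $9e/16$. So $x\in A(\bF_q)$ is exactly equidistributed modulo it. The average of $c_F(x)$ times the indicator that all points of $G$ are bad is then a product of local averages. Summing these products with signs over all $F$ and all finite sets $G$ gives $m_n$. Since $\prod_\pi(1+(r+1)|\pi|^{-3/2})$ converges, the sets of degree greater than $e/4$ contribute $O(q^{2n-e/8})$. This is again within the stated bound.
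\end{proof}

\begin{lemma}
\label{lemma:large}
For $n\geq e/16$, we have
$$
 \Big|\frac1{|A|}\sum_{x\in U(\bF_q)}c_n(x)\Big|\leq Q^eq^{n-e/(8r\mu^2)}.
$$
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:vanishing} and duality, $H^i_c(U_k,\Lambda^n\cH)=0$ for $i\geq2\dim A-e/(4r\mu^2)$. The eigenvalues of Frobenius on $H^i_c$ have absolute value at most $q^{n+i/2}$ \cite{Del80}. Now use the trace formula and Proposition~\ref{prop:betti}.
\end{proof}

\subsection{Fibers of rank one}

For $x\in U(\bF_q)$, put
$$
 \Xi(x)=\sum_{n=0}^N(N-2n)\,c_n(x)\,q^{-n}=N\,L_x(1/q)-\frac2q\,L_x'(1/q).
$$
By the functional equation, the sequence $c_n(x)q^{-n}$ is symmetric or antisymmetric under $n\mapsto N-n$. In the first case $\Xi(x)=0$, and in the second $L_x(1/q)=0$. So if $\Xi(x)\neq0$, then $E_{t_x}$ has analytic rank exactly one.

\begin{thm}
\label{thm:moment}
There is a constant $q_0(r)$ such that, for every fixed $q\geq q_0(r)$,
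$$
 \frac1{|A|}\sum_{x\in U(\bF_q)}\Xi(x)=N\,M(1/q)-\frac2q\,M'(1/q)+o(1)
 \qquad\text{as }e\to\infty.
$$
\end{thm}

\begin{proof}
Choose $q_0(r)>r$, increasing in $r$, so that $Qq^{-1/(8r\mu^2)}\leq1/2$ for $q\geq q_0(r)$. This is possible because $Q$ and the upper bound for $\mu$ depend only on $r$. Multiply the estimates of Lemmas~\ref{lemma:small} and~\ref{lemma:large} by $(N-2n)q^{-n}$ and add. The errors total $O(N^22^{-e})$. The main term is $\sum_{n\leq e/16}(N-2n)m_nq^{-n}$. By Lemma~\ref{lemma:euler}, it differs from the full series by $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main_rankOne}]
Suppose we are given nonempty open subsets of $\bP^1(K_v)$ for finitely many places $v$. Shrink each to a closed disc that contains no geometric point of the bad locus. For each such $v$ there is a lattice in $K_v^2$ for which the disc consists of the points that do not reduce to $\infty$, while all bad points reduce to $\infty$. Choose the bundle $\cE$ of \S\ref{subsect:sections} with these completions, and include these places in $S$. For $x\in U(\bF_q)$ the section $t_x$ avoids $\cD$ over $S$, so $t_x$ lies in the given open sets.

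The constant $q_0(r)$ does not depend on $\cE$ or $S$. By Lemma~\ref{lemma:euler} and Theorem~\ref{thm:moment}, for large $e$ there is $x\in U(\bF_q)$ with $\Xi(x)\neq0$. Then $E_{t_x}$ has analytic rank one. The Birch and Swinnerton-Dyer conjecture holds for elliptic curves of analytic rank one over global function fields \cite[\S1.2]{Qiu22}. Hence $E_{t_x}(K)$ has rank one.
\end{proof}

\section{Density of rational points}
\label{sect:density}

\subsection{K3 surfaces and rational surfaces}

\begin{proof}[Proof of Corollary~\ref{cor:main_K3}]
The surface has at most $24$ geometric singular fibers. If $T$ has no nonzero Galois invariants, Theorem~\ref{thm:main_rankOne} gives infinitely many fibers of positive rank, so $X(K)$ is dense.

Otherwise, recall that $T$ is the orthogonal complement of the zero section and the fiber components in $H^2(X_{\overline K},\Ql(1))$. The Tate conjecture holds for $X$. This is clear for geometrically rational surfaces, and it is the main theorem of \cite{MP15} for K3 surfaces over finitely generated fields of odd characteristic. By the Shioda--Tate formula, $X$ has a section of infinite order over $K$. Its multiples are infinitely many copies of $\bP^1_K$, so $X(K)$ is again dense.
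\end{proof}

\subsection{Proof of uniform potential density}

The next lemma removes the hypothesis on multiplicative reduction.

\begin{lemma}
\label{lemma:baseChange}
Let $E$ be an elliptic curve over $K(t)$ with $j(E)\notin K$ whose bad points are separable and have total degree at most $r$. Then there is a non-constant map $\phi\colon\bP^1_K\to\bP^1_K$ such that $\phi^*E$ satisfies the first hypothesis of Theorem~\ref{thm:main_rankOne} with $r(2r+1)$ in place of $r$.
\end{lemma}

\begin{proof}
We may assume that $\infty$ is a good point. Let $f$ be the minimal polynomial of a pole of $j(E)$. Since $f$ is separable, there is a polynomial $\phi_0$ of degree less than $2\deg f$ with $\phi_0\equiv t$ and $\phi_0'\equiv0$ modulo $f$. Take $\phi=\phi_0+(\alpha+\beta t)f^2$ with general $\alpha,\beta\in K$. It has ramification index exactly two at the roots of $f$, so $\phi^*E$ is multiplicative there.

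At any other finite point, the value and the derivative of $\phi$ are independent affine functions of $(\alpha,\beta)$. So a general $\phi$ has no other ramification over the bad locus. The bad points of $\phi^*E$ are therefore separable, and their degree is at most $r\deg\phi\leq r(2r+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main_density}]
Let $X/K$ belong to the collection. The polynomial $4a^3+27b^2$ has degree at most $3d$. Let $p^i$ be the largest power of $p$ with $p^i\leq3d$. Over $K^{1/p^i}$, which is a global function field of degree $p^i$ over $K$, the reduced zero locus of this polynomial is geometrically reduced. Put $r=3d+1$ and $r'=r(2r+1)$. After a constant field extension of degree at most $\lceil\log_5q_0(r')\rceil$, we obtain a field $K_1$ whose constant field has at least $q_0(r')$ elements. Fix $2r'+1$ distinct classes in $K_1^\times/K_1^{\times2}$.

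A general line in $\A^m$ over $K_1$ meets the reduced discriminant transversally, and $j$ is non-constant on it. So Lemma~\ref{lemma:baseChange} applies to the restriction of the fibration to this line. The representation $T$ attached to the resulting curve $\phi^*E$ has dimension at most $2r'$. A quadratic twist by a class $c$ replaces $T$ by $T\otimes\chi_c$, where $\chi_c$ is the quadratic character of $c$. At most $2r'$ of these representations have nonzero invariants. Hence Theorem~\ref{thm:main_rankOne} applies to the twist by one of our fixed classes $c$. For this class, the $K_1(\sqrt c)$-points of $X$ are dense in the surface lying over the line.

There are only finitely many classes, so one class $c$ works for a Zariski dense set of lines. Then $X(L)$ is dense for $L=K_1(\sqrt c)$, and
$$
 [L:K]\leq 6d\,\lceil\log_5q_0(r')\rceil.
$$
This bound depends only on $d$.
\end{proof}

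\begin{thebibliography}{EVW16}
\small

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BT00]{BT00} F.~Bogomolov and Yu.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. \textbf{4} (2000).

\bibitem[Bry86]{Bry86} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986).

\bibitem[Cam04]{Cam04} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004).

\bibitem[CDO03]{CDO03} D.~Cohen, A.~Dimca, and P.~Orlik, \emph{Nonresonance conditions for arrangements}, Ann. Inst. Fourier \textbf{53} (2003).

\bibitem[CTS26]{CTS26} J.-L.~Colliot-Th\'el\`ene and A.~Skorobogatov, \emph{Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.

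\bibitem[CCH05]{CCH05} B.~Conrad, K.~Conrad, and H.~Helfgott, \emph{Root numbers and ranks in positive characteristic}, Adv. Math. \textbf{198} (2005).

\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[Des19]{Des19} J.~Desjardins, \emph{On the variation of the root number in families of elliptic curves}, J. Lond. Math. Soc. \textbf{99} (2019).

\bibitem[EVW16]{EVW16} J.~Ellenberg, A.~Venkatesh, and C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[Gon26]{Gon26} T.~Gong, \emph{On potential density of rational points on hyperkahler varieties}, arXiv:2611.00311.

\bibitem[Guo18]{Guo18} N.~Guo, \emph{Wildly compatible systems and six operations}, arXiv:1801.06065.

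\bibitem[Hel04]{Hel04} H.~Helfgott, \emph{On the behaviour of root numbers in families of elliptic curves}, preprint (2004).

\bibitem[Kat93]{Kat93} N.~Katz, \emph{Affine cohomological transforms, perversity, and monodromy}, J. Amer. Math. Soc. \textbf{6} (1993).

\bibitem[Kat01]{Kat01} N.~Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001).

\bibitem[Kat05]{Kat05} N.~Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Stud. \textbf{159}, Princeton, 2005.

\bibitem[KW01]{KW01} R.~Kiehl and R.~Weissauer, \emph{Weil conjectures, perverse sheaves and $\ell$-adic Fourier transform}, Springer, 2001.

\bibitem[LN20]{LN20} K.-W.~Lai and M.~Nakahara, \emph{Uniform potential density for rational points on algebraic groups and elliptic K3 surfaces}, arXiv:2010.00563.

\bibitem[Ma26]{Ma26} Z.~Y.~Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\bF_q[t]$}, arXiv:2606.26440.

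\bibitem[MP15]{MP15} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. \textbf{201} (2015).

\bibitem[MM91]{MM91} M.~R.~Murty and V.~K.~Murty, \emph{Mean values of derivatives of modular $L$-series}, Ann. of Math. \textbf{133} (1991).

\bibitem[Org03]{Org03} F.~Orgogozo, \emph{Alt\'erations et groupe fondamental premier \`a $p$}, Bull. Soc. Math. France \textbf{131} (2003).

\bibitem[Qiu22]{Qiu22} C.~Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, Math. Ann. \textbf{384} (2022); arXiv:1903.02092.

\bibitem[RS98]{RS98} M.~Rosen and J.~Silverman, \emph{On the rank of an elliptic surface}, Invent. Math. \textbf{133} (1998).

\bibitem[Saw21]{Saw21} W.~Sawin, \emph{Square-root cancellation for sums of factorization functions over squarefree progressions in $\bF_q[t]$}, arXiv:2102.09730.

\bibitem[SS22]{SS22} W.~Sawin and M.~Shusterman, \emph{M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields}, Invent. Math. \textbf{229} (2022).

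\bibitem[Ulm17]{Ulm17} D.~Ulmer, \emph{Rational curves on elliptic surfaces}, J. Algebraic Geom. \textbf{26} (2017).

\bibitem[Vid04]{Vid04} I.~Vidal, \emph{Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. \textbf{13} (2004).

\end{thebibliography}
\end{document}
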